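\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Semimetric spaces and the Bergman property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group has the Bergman property if it has finite diameter with respect to
every set which generates it as a group. Using actions on spaces with
asymmetric distances, we show that such a group may have infinite diameter
with respect to a set which generates it as a monoid. Indeed, every
left-invariant integer-valued semimetric on a group is the restriction of a
monoid word metric on some simple group with the Bergman property. We also
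prove that no countably infinite group has the Bergman property. These results
answer two questions going back to Bergman's work on symmetric groups.
\end{abstract}

\maketitle

\section{Introduction}

A group which is not finitely generated has no preferred word metric, and one
might expect its Cayley graphs to have little in common. It was therefore a
surprise when Bergman \cite{Bergman} proved that \textit{every} connected
Cayley graph of an infinite symmetric group has finite diameter. A group
which behaves in this way is said to have the \textit{Bergman property}, or
to be \textit{Cayley bounded}. Bergman in fact proved more: if a set generates
the symmetric group as a monoid, then words of bounded length suffice even
when inverses are forbidden. This is the \textit{semigroup Bergman property}.
Both properties have since been established for many other groups (see for
example \cite{Cornulier, CorsonShelah, DrosteGobel, KechrisRosendal}).

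Nearly all of these groups are \textit{strongly bounded}, which means that
all their isometric actions on metric spaces have bounded orbits. Strong
boundedness implies the semigroup Bergman property, and is impossible for a
countably infinite group. Two basic questions, which go back to
\cite{Bergman}, ask whether the Bergman property by itself has these
consequences. Does it imply the semigroup Bergman property? And can a
countably infinite group possess it? The closest earlier work of which we are
aware is that of Khelif \cite{Khelif}, who found an uncountable group which has
the Bergman property without being strongly bounded. Maltcev, Mitchell and
Ru\v{s}kuc \cite{MMR}, who record the first question as open, showed that
Khelif's group does have the semigroup Bergman property. In the direction of
the second question, Corson and Shelah \cite{CorsonShelah} constructed strongly
bounded groups of cardinality $\aleph_1$. We know of no previous solution to
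either question.

Here we answer both in the negative. Our approach to the first comes from
Gray and Kambites \cite{GrayKambites}, who extended the \v{S}varc--Milnor Lemma
to groups acting on \textit{semimetric spaces}, where the distance from $x$ to
$y$ need not equal that from $y$ to $x$. Their actions are proper, and this
forces the space to be symmetric up to bounded distortion. We ask instead that
point stabilisers be strongly bounded. The correspondence between the group
and the space survives this change, but the symmetry does not. We are thus
able to build an unbounded directed graph, with a transitive group of
automorphisms, such that every connected invariant undirected graph on the
same vertices has diameter at most $2$. The construction is flexible enough to
embed any group, with any left-invariant integer-valued semimetric,
isometrically in a directed Cayley graph of a simple group with the Bergman
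property. The groups obtained are uncountable, and our answer to the second
question shows that they have to be. That answer is proved directly, by
repeatedly subdividing the edges of a Cayley graph.

The rest of the article is in six sections.
Section~\ref{sec_words} fixes terminology and collects some facts about
strongly bounded groups. Section~\ref{sec_actions} gives the form of the
\v{S}varc--Milnor Lemma which we need. In Section~\ref{sec_gauged} we develop
methods for enlarging a semimetric space together with a group acting on it,
and in Section~\ref{sec_monoid} we use them to separate the two Bergman
properties (Theorem~\ref{thm_embed}). Section~\ref{sec_countable}, which can
be read independently of Sections~\ref{sec_actions} to~\ref{sec_monoid},
treats countable groups (Theorem~\ref{thm_countable}). We close in
Section~\ref{sec_examples} with an explicit countable directed graph whose
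automorphism group has one Bergman property but not the other.

\section{Semimetrics and Word Lengths}\label{sec_words}

In this section we recall the notions to be studied, and identify what a
group separating the two Bergman properties must look like. We write
$\N=\{0,1,2,\dots\}$, and groups act on the left. Our geometric language is
that of \cite{GrayKambites}, except that we need only finite integer distances.

\begin{definition}[Semimetric space]
A \emph{semimetric} on a set $X$ is a function $d:X\times X\to\N$ which
vanishes exactly on the diagonal and satisfies $d(x,z)\leq d(x,y)+d(y,z)$.
It is \emph{quasi-metric} if there are constants $\lambda,\epsilon$ with
$d(y,x)\leq\lambda d(x,y)+\epsilon$ for all $x,y$. It is an \emph{ultrametric}
if it is symmetric and satisfies $d(x,z)\leq\max(d(x,y),d(y,z))$.
\end{definition}

A surjection $f:(X,d)\to(X',d')$ is a \textit{quasi-isometry} if there are
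constants $\lambda\geq1$ and $\epsilon\geq0$ such that
\[
\lambda^{-1}d(x,y)-\epsilon\leq d'(f(x),f(y))\leq\lambda d(x,y)+\epsilon
\]
for all $x,y\in X$. In this case $d$ is bounded if and only if $d'$ is.
A strongly connected directed graph is a semimetric space, $d(x,y)$ being the
least length of a directed path from $x$ to $y$. We call a directed graph
\textit{symmetric} if the reverse of each edge is an edge.

If $U$ generates a group $G$ as a monoid, we write $|g|_U$ for the least
number of factors in an expression for $g$ as a product of elements of $U$,
and $d_U(g,h)=|g^{-1}h|_U$ for the associated semimetric.

\begin{definition}[Bergman properties]
A group $G$ has the \emph{semigroup Bergman property} if $d_U$ is bounded for
every monoid generating set $U$. It has the \emph{Bergman property} if this
holds whenever in addition $U=U^{-1}$.
\end{definition}

\begin{proposition}\label{prop_quasi}
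Let $G$ have the Bergman property, and let $U$ generate $G$ as a monoid. Then
the following are equivalent:
\begin{itemize}
\item[(i)] $d_U$ is bounded;
\item[(ii)] $d_U$ is quasi-metric;
\item[(iii)] for some $n$ the set
$T_n=\{g:|g|_U\leq n,\ |g^{-1}|_U\leq n\}$ generates $G$.
\end{itemize}
These conditions hold if $G=U\cup U^{-1}$.
\end{proposition}
\begin{proof}
Clearly (i) implies (ii), and (ii) implies that $U\subseteq T_n$ for some $n$.
If $T_n$ generates $G$ then, being closed under inverses, it does so in a
bounded number of steps, and (i) follows.

Suppose that $G=U\cup U^{-1}$. Let $g\notin U$, and let $g=u_1\cdots u_r$ be a
shortest expression over $U$, so that $r\geq2$. No product $u_iu_{i+1}$ lies in
$U$, so $(u_iu_{i+1})^{-1}\in U$. Hence $u_i^{-1}=u_{i+1}(u_iu_{i+1})^{-1}$ and
$u_{i+1}^{-1}=(u_iu_{i+1})^{-1}u_i$ have length at most $2$, and so
$g\in\langle T_2\rangle$. An element which lies in $U$ together with its
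inverse belongs to $T_2$. Thus $T_2$ generates $G$.
\end{proof}

So a group with the Bergman property but not the semigroup Bergman property
must be the union of a chain of proper subgroups $\langle T_n\rangle$. This
chain will appear below in the form of an invariant ultrametric.

\begin{definition}[Strongly bounded group]
A \emph{length function} on a group $G$ is a map $\ell:G\to\N$ with $\ell(1)=0$
and $\ell(gh)\leq\ell(g)+\ell(h)$. The group is \emph{strongly bounded} if
every length function on it is bounded.
\end{definition}

Since $\ell$ may be replaced by $g\mapsto\ell(g)+\ell(g^{-1})$, it is enough to
test symmetric length functions, and the definition agrees with that of
\cite{Cornulier}. Strong boundedness clearly passes to quotients and to
overgroups of finite index. An unbounded function is unbounded on some
countable set, so a group is strongly bounded if each of its countable subsets
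lies in a strongly bounded subgroup.

The next lemma includes Bergman's theorem for $\Sym(\N)$. Its proof is the
commutator argument of Galvin \cite{Galvin} and of Calegari and Freedman
\cite{CalegariFreedman}. All direct and wreath products are unrestricted.

\begin{lemma}\label{lem_wreath}
Let $\Omega$ be a countably infinite set and $(A_\lambda)$ a non-empty family
of groups. Then $P=\prod_\lambda(A_\lambda\wr\Sym(\Omega))$ is strongly bounded.
\end{lemma}
\begin{proof}
View $P$ as a group of permutations of $D\times\Omega$, where $D$ is the
disjoint union of the $A_\lambda$, and embed $\Sym(\Omega)$ in $P$ diagonally.
For $M\subseteq\Omega$ let $P_M$ consist of the elements supported on
$D\times M$. Let $\ell$ be a symmetric length function on $P$.

We claim that $\ell$ is bounded on $P_M$ if $M$ is infinite and co-infinite.
If not, choose $g_j\in P_M$ with $\ell(g_j)\geq j^2$ for $j\in\N$. Identify
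$\Omega$ with $M\times\Z^2$ in such a way that $M$ becomes $M\times\{(0,0)\}$.
Let $f\in P$ act as a copy of $g_j$ over $M\times\{(i,j)\}$ for all $i,j\geq0$,
and trivially elsewhere. Let $t$ send $(m,i,j)$ to $(m,i,j+1)$, and let $s$
send $(m,i,0)$ to $(m,i+1,0)$ and fix all other points. With $f_j=t^{-j}ft^j$
we have $g_j=f_jsf_j^{-1}s^{-1}$. Hence
$\ell(g_j)\leq4j\ell(t)+2\ell(f)+2\ell(s)$, a contradiction for large $j$.

Now partition $\Omega$ into infinite sets $I,J,L$, and put $M_1=I\cup J$,
$M_2=J\cup L$ and $S_i=\Sym(M_i)$. Let $\sigma\in\Sym(\Omega)$. At least one of
$J\setminus\sigma(I)$ and $J\setminus\sigma(L)$ is infinite. In the first case
there is $\beta\in S_2$ such that $\beta\sigma(I)$ is a co-infinite subset of
$M_1$, and then there is $\alpha\in S_1$ such that $\alpha\beta\sigma$ fixes
$I$ pointwise. Thus $\sigma\in S_2S_1S_2$. In the second case, symmetrically,
$\sigma\in S_1S_2S_1$. So $\Sym(\Omega)=(S_1S_2)^2$. The product of the base
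groups lies in $P_{M_1}P_{M_2}$, so $P=(P_{M_1}P_{M_2})^3$ and $\ell$ is bounded.
\end{proof}

\section{Actions with Strongly Bounded Stabilisers}\label{sec_actions}

In this section we translate the two Bergman properties into statements about
invariant directed graphs. By \cite[Theorem~1]{GrayKambites}, a group acting
isometrically, outward properly and cocompactly on a geodesic semimetric space
with a basepoint is finitely generated and quasi-isometric to the space, which
must therefore be quasi-metric. Proposition~\ref{prop_quasi} shows that we have
to avoid this last conclusion, so we replace properness by a condition on
stabilisers. For symmetric metrics, a similar replacement underlies the work
of Rosendal \cite{Rosendal}.

\begin{theorem}\label{thm_sm}
Let $G$ act transitively on a set $X$, and let $K$ be the stabiliser of a point
$o\in X$.
\begin{itemize}
\item[(i)] Let $d$ be the semimetric of a strongly connected $G$-invariant
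directed graph on $X$. Then $U=\{g\in G:d(o,go)\leq1\}$ contains $K$ and
generates $G$ as a monoid, and $|g|_U=d(o,go)$ for all $g\notin K$.
\item[(ii)] Suppose that $K$ is strongly bounded, and let $V$ generate $G$ as
a monoid. Then the edges $go\to gvo$, for $g\in G$ and $v\in V$, form a
strongly connected $G$-invariant directed graph on $X$, and $g\mapsto go$ is a
quasi-isometry from $(G,d_V)$ to this graph.
\end{itemize}
\end{theorem}
\begin{proof}
(i) Let $g\notin K$ and let $o=x_0,x_1,\dots,x_n=go$ be a shortest directed
path. Choose $g_i\in G$ with $g_io=x_i$, taking $g_0=1$ and $g_n=g$. Each
$g_{i-1}^{-1}g_i$ lies in $U$, so $|g|_U\leq n$. The reverse inequality follows
from the triangle inequality.

(ii) Let $c$ bound the length function $|\cdot|_V$ on $K$. There is an edge
from $go$ to $ho$ exactly when $g^{-1}h\in KVK$. So the graph is strongly
connected, and a path of length $n$ from $go$ to $ho$ gives
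$g^{-1}h\in K(VK)^n$. Its semimetric $d$ therefore satisfies
\[
d(go,ho)\leq d_V(g,h)\leq(c+1)\,d(go,ho)+c. \qedhere
\]
\end{proof}

A symmetric graph in (i) gives $U=U^{-1}$, while $V=V^{-1}$ in (ii) gives a
symmetric graph. This yields the following.

\begin{corollary}\label{cor_dictionary}
Let $G$ act transitively on $X$ with strongly bounded point stabilisers. Then
$G$ has the semigroup Bergman property if and only if every strongly connected
$G$-invariant directed graph on $X$ is bounded. It has the Bergman property if
and only if every symmetric such graph is bounded.
\end{corollary}

We shall control the symmetric graphs by means of the next condition.

\begin{definition}[Absorbing ultrametric]
Let $G$ act on $X$. A $G$-invariant ultrametric $v$ on $X$ is \emph{absorbing}
if it is unbounded and, for all distinct $x,y\in X$, there is $m\in\N$ with the
following property: every $G$-orbit in $X\times X$ on which $v\geq m$ contains
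both $(x,z)$ and $(y,z)$ for some $z\in X$.
\end{definition}

\begin{proposition}\label{prop_absorb}
Let $G$ act transitively on $X$ with strongly bounded point stabilisers. If
there is an absorbing ultrametric on $X$, then $G$ has the Bergman property.
\end{proposition}
\begin{proof}
Let $v$ be absorbing, and consider a connected symmetric $G$-invariant graph
on $X$. If $v$ were bounded on its edges, the ultrametric inequality would make
$v$ bounded on $X\times X$. So the edge set contains orbits on which $v$ is
arbitrarily large, and any two distinct vertices have a common neighbour. Now
apply Corollary~\ref{cor_dictionary}.
\end{proof}

Observe that the path from $x$ to $y$ found here crosses one edge of an orbit
forwards and another backwards. It gives no information about directed
distances.

\section{Gauged Spaces and Amalgams}\label{sec_gauged}

In this section we introduce semimetric spaces carrying an auxiliary
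ultrametric, and show how to extend group actions on them. The constructions
are adapted from the usual amalgamation of metric spaces, and are in the
spirit of Uspenskij's work \cite{Uspenskij} on the Urysohn space.

\begin{definition}[Gauged space]
A \emph{gauged space} is a non-empty set $X$ with a semimetric $d$ and an
ultrametric $v$ such that
\[
v(x,y)\leq d(x,y)+d(y,x)\quad\text{for all }x,y\in X.
\]
The \emph{type} of a pair $(x,y)$ is the triple $(d(x,y),d(y,x),v(x,y))$.
\end{definition}

Thus a step between points which are far apart for $v$ may be short, provided
that the return journey is long. Subspaces are non-empty and carry the
restrictions of $d$ and $v$. Embeddings, automorphisms and group actions are
required to preserve both functions. Actions need not be faithful.

\begin{lemma}\label{lem_amalgam}
Let $(Y_i)$ be a family of gauged spaces with a common subspace $B$, such that
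$Y_i\cap Y_j=B$ for $i\neq j$. Then $\bigcup_iY_i$ becomes a gauged space,
having each $Y_i$ as a subspace, if for $x\in Y_i$ and $y\in Y_j$ with
$i\neq j$ we put
\[
d(x,y)=\min_{b\in B}\big(d(x,b)+d(b,y)\big),\qquad
v(x,y)=\min_{b\in B}\max\big(v(x,b),v(b,y)\big).
\]
\end{lemma}
\begin{proof}
Call a finite sequence of points a \textit{chain} if any two consecutive
points lie in a common $Y_i$. Define $d(x,y)$ as the least sum of $d$, and
$v(x,y)$ as the least maximum of $v$, over the steps of a chain from $x$ to
$y$. These are a semimetric and an ultrametric. An interior point of a chain
can be deleted, without increasing either quantity, if it lies in a single
$Y_i$ with both its neighbours. By such deletions any chain can be reduced to
one with at most one interior point, lying in $B$, and to one with no interior
point if its ends lie in a common $Y_i$. So $d$ and $v$ extend the given
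functions and obey the stated formulae.

Finally let $x\in Y_i$ and $y\in Y_j$ with $i\neq j$, put $L=d(x,y)+d(y,x)$,
and choose $b\in B$ with $d(x,y)=d(x,b)+d(b,y)$. The triangle inequality gives
$d(x,b)+d(b,x)\leq L$ and $d(b,y)+d(y,b)\leq L$. Hence $v(x,b)$ and $v(b,y)$
are at most $L$, and so is $v(x,y)$.
\end{proof}

We call this space the \textit{amalgam} of the $Y_i$ over $B$.

\begin{lemma}\label{lem_induce}
Let a group $A$ act on a subspace $B$ of a gauged space $Y$, and suppose that
the action of a subgroup $C\leq A$ has been extended to $Y$. Then $A$ acts on a
gauged space $Z\supseteq Y$ in a way which extends both the action of $A$ on
$B$ and that of $C$ on $Y$.
\end{lemma}
\begin{proof}
Let $Z$ be the disjoint union of $B$ and the quotient of
$A\times(Y\setminus B)$ by the identifications $(ac,y)=(a,cy)$ for $c\in C$.
Then $A$ acts on the set $Z$. On identifying $y\in Y\setminus B$ with $(1,y)$,
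we see that this action extends the two given ones. The translates $aY$
belonging to distinct cosets $aC$ meet exactly in $B$. Transport the structure
of $Y$ to $aY$ by means of $a$. The result depends only on $aC$, since $C$ acts
by automorphisms of $Y$, and it induces the original structure on $B$, since
$A$ acts by automorphisms of $B$. Make $Z$ the amalgam of these translates over
$B$. Each element of $A$ preserves $B$ and permutes the translates by
isomorphisms, so is an automorphism of $Z$.
\end{proof}

\begin{lemma}\label{lem_product}
Let $G$ act on a gauged space $X$, and let $A$ act on a subspace $B$ of $X$.
Let $C$ be a common subgroup of $G$ and $A$ whose two actions agree on $B$.
Then the amalgamated free product $G*_CA$ acts on a gauged space containing
$X$, extending both actions.
\end{lemma}
\begin{proof}
Put $Y_0=B$ and $Y_1=X$. Suppose that one of the two groups acts on $Y_{i-1}$
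and the other on $Y_i\supseteq Y_{i-1}$, and that the two actions of $C$ agree
on $Y_{i-1}$. By Lemma~\ref{lem_induce} the action of the first group extends
to a space $Y_{i+1}\supseteq Y_i$ in such a way that the two actions of $C$
agree on $Y_i$. Both groups act on $\bigcup_iY_i$, and their actions coincide
on $C$.
\end{proof}

\section{Group and Monoid Generating Sets}\label{sec_monoid}

We are now ready to show that the Bergman property places no restriction on
the behaviour of a monoid word metric along a subgroup.

Let $\Sigma$ be the quotient of $\Sym(\N)$ by the subgroup of finitely
supported permutations. This group is simple, by a theorem of Schreier and
Ulam \cite{SchreierUlam}, and strongly bounded, by Lemma~\ref{lem_wreath}.
Every countable group $C$ embeds in $\Sigma$, by way of its free action on
$C\times\N$. The use of a chain of length $\omega_1$ to obtain strong
boundedness in the next proof is modelled on \cite{Cornulier}.

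\begin{theorem}\label{thm_embed}
Let $H$ be a group and $\ell$ a length function on $H$, not necessarily
symmetric, which vanishes only at the identity. Then there are a simple group
$G\geq H$ with the Bergman property, and a set $U$ generating $G$ as a monoid,
such that $G=UU^{-1}$ and $|h|_U=\ell(h)$ for all $h\in H$.
\end{theorem}
\begin{proof}
Make $H$ into a gauged space by putting $d(x,y)=\ell(x^{-1}y)$, and $v(x,y)=1$
for $x\neq y$. The group $H$ acts on this space by left translation. Let $o$
denote the point $1$. We first extend this action to an action of a group
$G\geq H$ on a gauged space $X\supseteq H$ with the following properties.
\begin{itemize}
\item[(a)] If $B$ is a finite subspace of $X$, then every gauged space
$B\cup\{z\}$ extending $B$ embeds in $X$ by a map fixing $B$ pointwise.
\item[(b)] If $\sigma$ is an automorphism of a finite subspace of $X$ and
$1\neq g\in G$, then some element of $G$ extends $\sigma$ and does not commute
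with $g$.
\item[(c)] Every countable subgroup of the stabiliser $K$ of $o$ lies in a
subgroup of $K$ isomorphic to $\Sigma$.
\end{itemize}

Suppose we have already reached an action of $G'$ on $X'$. Any single instance
of these requirements can be met in a further extension. For (a), form the
amalgam of $X'$ and $B\cup\{z\}$ over $B$, and extend the action of $G'$ using
Lemma~\ref{lem_induce} with $C$ trivial. For (b), apply
Lemma~\ref{lem_product} to $G'*\Z$, with the generator of $\Z$ acting as
$\sigma$. For (c), given a countable group $C\leq G'$ fixing $o$, apply
Lemma~\ref{lem_product} to $G'*_C\Sigma$, with $\Sigma$ acting on $\{o\}$.
An instance once met remains so in all extensions. By well-ordering the
instances arising from $(G',X')$, and taking unions at limit stages, we
obtain an extension meeting them all. Repeat this procedure $\omega_1$ times,
again taking unions at limits, and let $(G,X)$ be the union. Each instance for
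$(G,X)$ involves only countably many points and group elements, so arises at
some stage and is met at the next. Thus (a), (b) and (c) hold.

By (c), the group $K$ is non-trivial and strongly bounded. It is also simple,
since any two of its elements lie in a simple subgroup. As $G\neq1$,
property (b) shows that every automorphism of a finite subspace is induced by
an element of $G$.

The key geometric fact is the following.
\begin{itemize}
\item[$(*)$] Let $x\neq y$, and let $a,b,m$ be positive integers with
$d(x,y)+d(y,x)\leq m\leq a+b$. Then there is $z\in X$ such that $(x,z)$ and
$(y,z)$ both have type $(a,b,m)$.
\end{itemize}
By (a), it suffices to check that these values define a gauged space on three
points. The triangle inequalities with $z$ as the middle point hold because
$d(x,y)$ and $d(y,x)$ are at most $a+b$, and the others are immediate. The
ultrametric inequality holds because $v(x,y)\leq m$, and the inequality
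relating $v$ to $d$ holds because $m\leq a+b$.

Next we show that $G$ is transitive on points, and on pairs of any given type.
For $x\neq y$, apply $(*)$ with $a=b=m$ large. The subspaces $\{x,z\}$ and
$\{y,z\}$ both admit a transposition as an automorphism, so $x$, $z$ and $y$
lie in one orbit. Now suppose that $x\neq y$ and that $(o,x)$ and $(o,y)$ have
the same type $(a,b,m)$. Amalgamate $\{o,x,y\}$ over $\{o\}$ with a space
$\{o,z\}$ in which $(o,z)$ has this type too. By (a) we may take $z\in X$.
Since $d(x,z)=a+b=d(z,x)$, interchanging $x$ and $z$ is an automorphism of
$\{o,x,z\}$. The same holds with $y$ in place of $x$, so some element of $K$
takes $x$ to $y$.

By (a) there are pairs of type $(m,m,m)$ for all $m\geq1$, so $v$ is unbounded.
Together with $(*)$ and the previous paragraph, this says that $v$ is
absorbing. By Proposition~\ref{prop_absorb}, $G$ has the Bergman property.

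We turn to the generating set. Suppose that $(x,y)$ has type $(a,b,m)$ with
$a\geq2$. Place points $x,z,y$ at positions $0,1,a$ on a directed cycle of
length $a+b$, and give $v$ the value $m$ on distinct points. This is a gauged
space extending $\{x,y\}$, so by (a) there is $z\in X$ with $d(x,z)=1$ and
$d(z,y)=a-1$. By induction, $d$ is the semimetric of the directed graph whose
edges are the pairs $(x,y)$ with $d(x,y)=1$. By Theorem~\ref{thm_sm}(i), the
set $U=\{g:d(o,go)\leq1\}$ generates $G$ as a monoid, and
$|h|_U=d(o,ho)=\ell(h)$ for $1\neq h\in H$. If $g\notin K$, then $(*)$ with
$a=1$ and $b=m$ large gives a point $uo$, where $u\in G$, with
$d(o,uo)=d(go,uo)=1$. Both $u$ and $g^{-1}u$ lie in $U$, so $g\in UU^{-1}$.
As $K\subseteq U$, we have $G=UU^{-1}$.

Finally, let $N$ be a normal subgroup of $G$ containing an element $g\neq1$.
By (b) there is $t\in G$ which fixes $o$ and $g^{-1}o$ and does not commute
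with $g$. Then $gtg^{-1}t^{-1}$ is a non-trivial element of $N\cap K$. So $N$
contains the simple group $K$, and hence every point stabiliser. By $(*)$ and
transitivity on pairs of each type, any point can be taken to any other by an
element which fixes a point. Thus $N$ is transitive and contains $K$, and so
$N=G$.
\end{proof}

Taking $H=\Z$ and $\ell(n)=|n|$ answers the first question of the introduction.

\begin{corollary}\label{cor_separate}
There is a simple group which has the Bergman property but not the semigroup
Bergman property.
\end{corollary}

In this example the Cayley graph with respect to $U$ has infinite diameter,
but has diameter $2$ once the directions of its edges are ignored. The last
statement of Proposition~\ref{prop_quasi} shows that $2$ is the least possible
value. For other group generating sets our bound on the diameter depends on
the generating set, through the constant $c$ in the proof of
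Theorem~\ref{thm_sm}.

\begin{question}
If there is a single bound on the diameters of all connected undirected Cayley
graphs of a group, must the group have the semigroup Bergman property?
\end{question}

\section{Countable Groups}\label{sec_countable}

In this section we answer the second question. A countably infinite group is
never strongly bounded, since it is either finitely generated or the union of
a strictly increasing sequence of subgroups. In the latter case, however, the
unbounded length function which this argument provides is not a word length.
The difficulty in building an unbounded word length is that generators added
late in a construction may create short words for elements considered earlier.

Throughout the section $G=\{g_1,g_2,\dots\}$ is a countably infinite group. For
$S\subseteq G$ we write $W_n(S)$ for the set of products of at most $n$
elements of $S\cup S^{-1}$. We begin by disposing of finite quotients.

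\begin{lemma}\label{lem_quotients}
If $G$ has arbitrarily large finite quotients, then it does not have the
Bergman property.
\end{lemma}
\begin{proof}
We construct finite sets $C_n$ and a descending chain of normal subgroups
$N_n$ of finite index such that $C_n\cup N_n$ generates $G$, beginning with
$C_0=\varnothing$ and $N_0=G$. Given $C_{n-1}$ and $N_{n-1}$, choose
$a\in N_{n-1}$ with $g_n\in\langle C_{n-1}\rangle a$. Choose also a normal
subgroup $N_n$ of $G$, contained in $N_{n-1}$, of large finite index $M$. A
strictly increasing chain of subgroups of $G/N_n$ has at most $\log_2M$ steps,
so $G/N_n$ is generated by the images of $C_{n-1}$ and of at most $\log_2M$
elements of $N_{n-1}$. Adjoin these elements and $a$ to $C_{n-1}$ to form
$C_n$. Then
\[
|W_n(C_n)|\leq(2|C_{n-1}|+2\log_2M+3)^n,
\]
and we take $M$ large enough that this is less than $M$. The set
$S=\bigcup_nC_n$ generates $G$ and is contained in $C_n\cup N_n$ for every
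$n$. So for each $n\geq1$ the set $W_n(S)$ does not even map onto $G/N_n$.
\end{proof}

For the remaining groups we use a lemma of B.~H.~Neumann \cite{Neumann}: if a
group is the union of finitely many subgroups, then one of them has finite
index.

\begin{lemma}\label{lem_ultra}
Suppose that $G$ has the Bergman property. Then there are an ultrafilter $p$
on $G$, a finite set $C\subseteq G$ and an integer $k\geq2$ such that
$W_k(A\cup C)=G$ for every $A\in p$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem_quotients}, $G$ has a smallest subgroup $N$ of finite index.
Then $N$ is infinite and has no proper subgroup of finite index. By Neumann's
lemma the sets $N\setminus L$, with $L$ a proper subgroup of $N$, have the
finite intersection property. Let $p$ be an ultrafilter on $G$ containing them.
If $A\in p$ then the subgroup $\langle A\cap N\rangle$ belongs to $p$, so
equals $N$. Hence if $C_0$ is a transversal for $N$, then $A\cup C_0$ generates
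$G$ for every $A\in p$.

Suppose that no $C$ and $k$ are as required. Starting from $A_0=G$, choose
$A_n\in p$ with $A_n\subseteq A_{n-1}$ and $W_n(A_n\cup C_{n-1})\neq G$, and
then obtain $C_n$ by adjoining to $C_{n-1}$ finitely many elements of $A_n$ so
that $g_n\in\langle C_n\rangle$. The set $S=\bigcup_nC_n$ generates $G$ and is
contained in $A_n\cup C_{n-1}$ for every $n\geq1$. So $W_n(S)\neq G$ for all
$n$, contrary to the Bergman property.
\end{proof}

Lemma~\ref{lem_ultra} lets us replace any proposed generator by $k$ others,
each of which, seen alone, is simply a typical element for $p$. If we repeat
the replacement many times, then no small set of the resulting generators
retains any information about the original one. The idea is that of secret
sharing \cite{Shamir}, applied recursively, with an ultrafilter in place of a
probability distribution.

\begin{theorem}\label{thm_countable}
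Every countably infinite group has a connected undirected Cayley graph of
infinite diameter. That is, no countably infinite group has the Bergman
property.
\end{theorem}
\begin{proof}
Suppose that $G$ has the Bergman property, and take $p$, $C$ and $k$ from
Lemma~\ref{lem_ultra}. For each $y\in G$ the sets
\[
\{(z_1,\dots,z_k)\in A\times\dots\times A:
y\in\langle C\cup\{z_1,\dots,z_k\}\rangle\},\qquad A\in p,
\]
are non-empty and closed under finite intersections. Fix an ultrafilter $q_y$
on the Cartesian power $G^k$ which contains them all. Each of the $k$
coordinate projections maps $q_y$ to $p$, whatever the element $y$.

Let $G^*=G\cup\{\infty\}$ be the one-point compactification of the discrete
set $G$. A function with values in $G^*$ has a limit along any ultrafilter on
its domain. This limit is $h\in G$ if the function equals $h$ on a member of
the ultrafilter, and is $\infty$ if there is no such $h$.

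By a \textit{ranked function} we mean a function $F:G^m\to G^*$, where
$m\geq0$, with a \textit{rank} in $\N$ attached to each of its $m$ variables.
For $n\geq1$ let $\F_n$ be the smallest set of ranked functions which is
closed under permuting variables (along with their ranks) and satisfies the
following conditions.
\begin{itemize}
\item[(1)] For $0\leq m\leq n$, each group word of length at most $n$ in
variables $x_1,\dots,x_m$ and constants from $C$ defines a member of $\F_n$,
with all variables of rank $0$.
\item[(2)] If $F\in\F_n$ has $m\geq1$ variables, then $\F_n$ contains
\[
(x_2,\dots,x_m)\mapsto\lim_{x\to p}F(x,x_2,\dots,x_m),
\]
the surviving variables keeping their ranks.
\item[(3)] If the first $l\geq2$ variables of $F\in\F_n$ all have rank $r$,
and $a_1,\dots,a_l$ are distinct elements of $\{1,\dots,k\}$, then $\F_n$
contains
\[
(y,x_{l+1},\dots,x_m)\mapsto
\lim_{z\to q_y}F(z_{a_1},\dots,z_{a_l},x_{l+1},\dots,x_m),
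\]
where $y$ has rank $r+1$ and the other variables keep their ranks.
\end{itemize}
Condition (1) supplies finitely many functions. Operations (2) and (3) can be
applied to a given function in only finitely many ways, and each reduces the
number of variables. So $\F_n$ is finite. Moreover (3) is used at most $n-1$
times in producing any member of $\F_n$, so all ranks occurring in $\F_n$ are
less than $n$.

A \textit{configuration} is a finite set $I$ of \textit{items}, each having a
\textit{label} in $G$ and a rank in $\N$. Different items may have the same
label. Let $V_n(I)\subseteq G^*$ be the set of all values obtained by taking
some $F\in\F_n$, assigning to its variables distinct items of the
corresponding ranks, and evaluating $F$ at their labels. This set is finite,
and it does not change if an item of rank at least $n$ is added to $I$. If all
items have rank $0$ and $L$ is the set of labels, then by (1)
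\begin{equation}\tag{$\dagger$}
W_n(C\cup L)\subseteq V_n(I).
\end{equation}

Suppose that $i\in I$ has label $y$ and rank $r+1$. For $z\in G^k$, let $I_z$
be obtained by \textit{splitting} $i$, that is, by replacing it with $k$ new
items of rank $r$ labelled $z_1,\dots,z_k$. We claim that
\begin{equation}\tag{$\ddagger$}
h\in G\setminus V_n(I)\quad\Longrightarrow\quad
\{z\in G^k:h\notin V_n(I_z)\}\in q_y.
\end{equation}
The choices of a function $F\in\F_n$ and of an assignment of items of $I_z$ to
its variables are finite in number, and do not depend on $z$. Fix one of them,
let $\phi(z)$ be the resulting value, and let $l$ be the number of new items
which it uses. If $l=0$, then $\phi$ is constant with value in $V_n(I)$. If
$l=1$, then $\phi$ depends on a single coordinate of $z$, so its limit along
$q_y$ is a limit along $p$ in one variable of $F$. This limit lies in $V_n(I)$
by (2), using the same old items. If $l\geq2$, then the limit of $\phi$ along
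$q_y$ lies in $V_n(I)$ by (3), using the same old items together with $i$. In
every case the limit differs from $h$, so $\{z:\phi(z)\neq h\}\in q_y$.
Intersecting these finitely many sets proves the claim.

We now construct configurations
$\varnothing=I_0\subseteq I_1\subseteq\cdots$, with all items of rank $0$ and
with label sets $L_n$, and elements $h_1,h_2,\dots$ of $G$, such that for
$n\geq1$
\[
g_n\in\langle C\cup L_n\rangle\qquad\text{and}\qquad
h_j\notin V_j(I_n)\quad(1\leq j\leq n).
\]
Given $I_{n-1}$, choose $h_n\in G\setminus V_n(I_{n-1})$, as we may since $G$
is infinite. Add an item with label $g_n$ and rank $n$. This changes none of
$V_1,\dots,V_n$. Now split items of positive rank, one at a time, until none
remains; this takes finitely many steps, since splitting lowers ranks. When
splitting an item with label $y$, choose $z$ so that
$y\in\langle C\cup\{z_1,\dots,z_k\}\rangle$ and so that $h_j$ stays outside
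$V_j$ for $1\leq j\leq n$. By $(\ddagger)$ and the choice of $q_y$, each of
these $n+1$ conditions defines a member of $q_y$, so they can be met
simultaneously. The configuration $I_n$ finally reached is as required.

The set $S=C\cup\bigcup_nL_n$ generates $G$. For every $j\geq1$ we have, by
$(\dagger)$,
\[
W_j(S)=\bigcup_{n\geq j}W_j(C\cup L_n)\subseteq\bigcup_{n\geq j}V_j(I_n),
\]
so $h_j\notin W_j(S)$. This contradicts the Bergman property.
\end{proof}

The Bergman property passes to quotients, because the full preimage of a
generating set is a generating set. Combining Theorem~\ref{thm_countable} with
the existence of a strongly bounded group of cardinality $\aleph_1$
\cite{CorsonShelah}, we obtain the following.

\begin{corollary}
Every countable quotient of a group with the Bergman property is finite. The
least cardinality of an infinite group with the Bergman property, or with the
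semigroup Bergman property, is $\aleph_1$.
\end{corollary}

\section{Examples}\label{sec_examples}

The groups of Theorem~\ref{thm_embed} come from a transfinite construction. In
this section we separate the two Bergman properties by a concrete group of
permutations of a countable set.

Let $X$ be the additive group of finitely supported sequences
$x=(x_2,x_3,\dots)$, where $x_i\in\Z$ for even $i$ and $x_i\in\Z/i\Z$ for odd
$i$. For $x\neq y$ let $v(x,y)$ be the largest $i$ with $x_i\neq y_i$, and put
$v(x,x)=0$. This is an ultrametric. Make $X$ into a directed graph by drawing
an edge from $x$ to $y$ whenever $i=v(x,y)$ is odd and $y_i=x_i+1$.

\begin{proposition}\label{prop_example}
The automorphism group $G$ of the directed graph $X$ has the Bergman property
but not the semigroup Bergman property.
\end{proposition}
\begin{proof}
Let $x\neq y$ and $i=v(x,y)$. We claim that $d(x,y)$ is the least positive
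residue of $y_i-x_i$ modulo $i$ if $i$ is odd, and is $i+1$ if $i$ is even.
Paths of these lengths are obtained by advancing coordinate $i$ or $i+1$
respectively, since the lower coordinates may be changed at will in each step.
Conversely, let $j$ be the largest value of $v$ on the edges of a path from $x$
to $y$. Then $j$ is odd, $j\geq i$, and each edge adds $0$ or $1$ to coordinate
$j$. If $j=i$ this gives the required lower bound. If $j>i$ then coordinate $j$
returns to its initial value, so the path has length at least $j\geq i+1$.
This proves the claim.

Thus $X$ is strongly connected and unbounded. The translations of $X$ are
automorphisms, so $G$ is transitive, and by Theorem~\ref{thm_sm}(i) it does not
have the semigroup Bergman property. Also $d(x,y)+d(y,x)$ is $i$ or $2i+2$
according as $i$ is odd or even, so any map preserving $d$ preserves $v$.

Let $X_i=\{x:v(0,x)\leq i\}$ for $i\geq1$, and let $\Gamma_i$ be the isometry
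group of the subspace $X_i$. The distance between points in different cosets
of $X_{i-1}$ in $X_i$ depends only on the two cosets, and is constant if $i$ is
even. Hence $\Gamma_i\cong\Gamma_{i-1}\wr\Sym(\Z)$ for even $i$. The stabiliser
$K$ of $0$ in $G$ preserves each shell $X_i\setminus X_{i-1}$, and for odd $i$
it preserves each coset of $X_{i-1}$ in that shell. Conversely, the formula for
$d$ shows that any isometries of the shells with the latter property combine
to give an element of $K$. Therefore
\[
K\cong\prod_{i\geq2\text{ even}}
\big(\Gamma_{i-1}\wr\Sym(\Z\setminus\{0\})\big)
\times\prod_{i\geq3\text{ odd}}(\Gamma_{i-1})^{i-1},
\]
which is strongly bounded by Lemma~\ref{lem_wreath}.

This description also shows that $K$ is transitive on each coset of $X_{i-1}$
in the $i$th shell. If $v(x,y)<v(x,z)=i$, then $z-x$ and $z-y$ lie in the same
such coset, so $(x,z)$ and $(y,z)$ lie in the same $G$-orbit. Every orbit of
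pairs contains a pair beginning with $x$, so $v$ is absorbing, and
Proposition~\ref{prop_absorb} completes the proof.
\end{proof}

It takes only one extra symmetry to restore the stronger property.

\begin{proposition}
The group $G$ of Proposition~\ref{prop_example} has index $2$ in a group with
the semigroup Bergman property.
\end{proposition}
\begin{proof}
The involution $\rho:x\mapsto-x$ reverses all edges of $X$, so it normalises
$G$, and it does not belong to $G$ since $X$ is not symmetric. The stabiliser
of $0$ in $\widehat{G}=G\cup G\rho$ is $K\cup K\rho$, which is strongly
bounded. Any two points $x$ and $y$ are interchanged by the element
$z\mapsto x+y-z$ of $\widehat{G}$, so every $\widehat{G}$-invariant directed
graph on $X$ is symmetric. By Corollary~\ref{cor_dictionary} applied to $G$,
such a graph is bounded if it is strongly connected. The same corollary
applied to $\widehat{G}$ now gives the result.
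\end{proof}

\end{document}
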